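\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Ctop}{\mathcal C^{\mathrm{top}}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\wt}{\widetilde}

\title{Flat Connections and Topological Concordance of Cables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $(2,1)$--cable of the figure-eight knot is not topologically slice. More generally, for every knot of finite topological concordance order with irreducible Alexander polynomial, the $(p,q)$--cables with $p\geq2$ and $q\geq1$ are linearly independent in the topological concordance group. It follows that rationally slice knots generate a subgroup of infinite rank in that group. The proof uses a version of the Fintushel--Stern argument which involves only nearly flat connections and holds for topological $4$--manifolds.
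\end{abstract}

\maketitle

\section{Introduction}

Counting reducible $SO(3)$--instantons is one of the oldest ways to restrict the definite smooth $4$--manifolds with a given boundary. The method goes back to Fintushel and Stern \cite{FS85}. When the reducible connection is flat, it constrains the Casson--Gordon invariants of the boundary \cite{FS87,Mat88,Rub88}. Fukumoto and Furuta \cite{FF00} found a Seiberg--Witten analogue of the method. Fukumoto and Taniguchi \cite{FT26} recently combined this with real Seiberg--Witten theory \cite{KMT24} in order to compute concordance invariants coming from $2^k$--fold branched covers.

A principal application of these invariants concerns cables. Let $K_{p,q}$ denote the $(p,q)$--cable of a knot $K$, where $p$ is the winding number and $\gcd(p,q)=1$. Miyazaki \cite{Miy94} showed that $K_{2n,1}$ is not ribbon if $K$ is fibered and negative amphichiral with irreducible Alexander polynomial. The simplest such $K$ is the figure-eight knot $4_1$. Its $(2n,1)$--cables are algebraically slice and rationally slice (see \cite{Kaw09}), and they were long regarded as possible counterexamples to the slice--ribbon conjecture.

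Dai--Kang--Mallick--Park--Stoffregen \cite{DKMPS24} proved that $(4_1)_{2,1}$ is not smoothly slice. Using the real invariants, Kang--Park--Taniguchi \cite{KPT24,KPT25} proved that every nontrivial cable of $4_1$ has infinite smooth concordance order. Earlier, Hom--Kang--Park--Stoffregen \cite{HKPS22} had shown that the knots $(4_1)_{2n+1,1}$, $n\geq1$, are smoothly linearly independent. All of these arguments need a smooth slice disk, and they leave open whether $(4_1)_{2,1}$ is topologically slice.

In this paper, we answer this question by returning to the method of Fintushel and Stern. Let $\Ctop$ denote the topological (locally flat) knot concordance group. An irreducible polynomial will always be nonconstant and irreducible over $\Q$.

\begin{thm}\label{thm:main}
Let $K$ be a knot of finite order in $\Ctop$ with irreducible Alexander polynomial. Then the cables
\[
K_{p,q}\qquad(p\geq2,\ q\geq1)
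\]
are linearly independent in $\Ctop$.
\end{thm}

A negative amphichiral knot has order at most two and satisfies $K_{p,-q}=-K_{p,q}$. Thus we obtain:

\begin{cor}
Let $K$ be a negative amphichiral knot with irreducible Alexander polynomial. Then every nontrivial cable of $K$ has infinite order in $\Ctop$, and a connected sum of such cables is topologically slice if and only if it is ribbon. In particular, $(4_1)_{2,1}$ is not topologically slice.
\end{cor}

The $(p,1)$--cables of a rationally slice knot are rationally slice. Taking $K=4_1$ gives the following.

\begin{cor}\label{cor:rational}
The kernel of the map from $\Ctop$ to the topological rational concordance group contains a subgroup isomorphic to $\Z^\infty$.
\end{cor}

\begin{rem}
Cha \cite{Cha07} found a subgroup $\Z_2^\infty$ in this kernel, and the smooth analogue of Corollary~\ref{cor:rational} is the main result of \cite{HKPS22}. To the best of our knowledge, no rationally slice knot was known to have infinite order in $\Ctop$, and Theorem~\ref{thm:main} is new even in the smooth category.
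\end{rem}

Without any assumption on the order of $K$, we prove a dichotomy.

\begin{thm}\label{thm:dichotomy}
Let $K$ be a knot whose Alexander polynomial is irreducible and not cyclotomic. Then at least one of the families $\{K_{p,q}\}_{p\geq2,\,q\geq1}$ and $\{K_{p,-q}\}_{p\geq2,\,q\geq1}$ is linearly independent in $\Ctop$.
\end{thm}

These results come from an inequality for twisted signatures of \emph{topological} $4$--manifolds. The notation is explained in Section~\ref{sec:notation}.

\begin{thm}\label{thm:ineq}
Let $X$ be a compact connected oriented topological $4$--manifold with $b_1(X)=b^+(X)=0$, whose boundary components $Y_0,\ldots,Y_s$, $s\geq1$, are rational homology spheres. Let $\ell$ be an odd prime, and let $\psi$ be a character on $X$ satisfying the following conditions.
\begin{itemize}
\item[(i)] The character $\psi$ is trivial on $Y_0$.
\item[(ii)] For $i\geq1$, its restriction to $Y_i$ has order $\ell$, is null-bordant, and satisfies $H_*(Y_i;\psi)=0$.
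\item[(iii)] If a character on $X$ equals $\psi$ on $Y_0\cup Y_1$, and equals $\psi$ or $\psi^{-1}$ on each other $Y_i$, then it equals $\psi$ on $\partial X$.
\end{itemize}
Then
\[
\chi(X)+\sigma(X;\psi)\geq-1 .
\]
\end{thm}

To apply gauge theory, we cap off $X$ and stabilize it until it becomes smooth. This makes $b^+$ positive, which ordinarily destroys the argument of Fintushel and Stern. However, the new homology classes are spherical, and the curvature of a nearly flat connection vanishes to first order on spherical classes. We can therefore discard the corresponding part of the anti-self-duality equation without creating new solutions near the flat connections.

The manifold $X$ is built from a cyclic cover of a slice disk exterior by attaching round handles along lifts of the companion tori. Theorem~\ref{thm:ineq} then determines the sign of a number attached to $K$, which we call its \emph{mean slope}. A relation among the cables forces this number to be positive, while it is zero if $K$ has finite order.

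\section{Preliminaries}

\subsection{Notation for twisted signatures}\label{sec:notation}
Manifolds are compact and oriented, and $4$--manifolds are topological unless a smooth structure is mentioned. We write $\chi$ for the Euler characteristic.

A \emph{character} on $X$ is a homomorphism $\psi\colon H_1(X;\Z)\to U(1)$. It defines a flat line bundle $\C_\psi$. We denote the associated homology groups, complex Betti numbers and signature by $H_*(X;\psi)$, $b_j(X;\psi)$, $b^\pm(X;\psi)$ and $\sigma(X;\psi)$. A class $\theta\in H^1(X;\Z)$ and a number $\omega\in U(1)$ determine a character $\omega^\theta$. A character of prime order $\ell$ on a closed $3$--manifold is \emph{null-bordant} if its class in $\Omega_3(B\Z_\ell)=H_3(B\Z_\ell;\Z)\cong\Z_\ell$ vanishes.

With a suitable sign convention, the $\rho$--invariant of \cite{APS75} satisfies
\[
\sigma(X;\psi)-\sigma(X)=\rho(\partial X,\psi).
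\]
This holds for topological $X$ as well. Indeed, $X$ becomes smoothable after a connected sum with a closed simply connected manifold \cite[8.6]{FQ90}, and this operation does not change the left-hand side. We use two standard properties.
\begin{itemize}
\item[(R1)] The function $\rho(Y,\cdot)$ is continuous at every $\psi$ with $H_*(Y;\psi)=0$.
\item[(R2)] If $Y$ is connected and $b_1(Y)=1$, then $\rho(Y,\omega^\theta)=0$ for $\omega$ near $1$.
\end{itemize}
For (R2), note that $Y$ is the zero-surgery on a null-homologous knot in a rational homology sphere. Its $\rho$--invariants are Levine--Tristram signatures of this knot, which vanish near $1$.

Let $A_1,A_2,A_3$ be $3$--manifolds with a common boundary $\Sigma$. Form $\Theta(A_1,A_2,A_3)$ by attaching the products $A_j\times[0,1]$ to $\Sigma\times D^2$ over three disjoint arcs in $\partial D^2$. Its boundary consists of the three closed manifolds $A_i\cup A_j$. Wall's theorem \cite{Wal69} states that, up to a universal sign, its twisted signature is the Maslov index $\tau(L_1,L_2,L_3)$ of the Lagrangians
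\[
L_j=\ker\bigl(H_1(\Sigma;\psi)\to H_1(A_j;\psi)\bigr).
\]
The Maslov index is antisymmetric and satisfies the cocycle identity \cite{CLM94}.

\subsection{Slopes of characters}\label{sec:slopes}
Let $E$ be a $3$--manifold with torus boundary and the rational homology of $S^1$. Let $(\mu,\lambda)$ be a basis of $H_1(\partial E;\Z)$ with $\lambda$ null-homologous in $E$, oriented like the meridian and longitude of a knot in $S^3$. For $g\in\Q$, let $E(g)$ be the Dehn filling along the slope spanned by $\mu+g\lambda$. This is a rational homology sphere. Let $E(\infty)$ be the filling along $\lambda$.

\begin{defn}
A character $\psi$ of odd prime order on $E$ is \emph{admissible} if it is trivial on $\partial E$, is null-bordant on $E(\infty)$, and satisfies $H_*(E(\infty);\psi)=0$.
\end{defn}

\begin{lem}\label{lem:slope}
For an admissible character $\psi$, the kernel of $H_1(\partial E;\C)\to H_1(E;\psi)$ is spanned by $\mu+c(\psi)\lambda$ for a real number $c(\psi)$. For every rational $g\neq c(\psi)$, the character $\psi$ is null-bordant on $E(g)$ and $H_*(E(g);\psi)=0$.
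\end{lem}

\begin{proof}
The Mayer--Vietoris sequence of $E(\infty)$ gives an isomorphism
\[
H_*(\partial E;\C)\to H_*(E;\psi)\oplus H_*(S^1\times D^2;\C).
\]
Hence $H_1(E;\psi)$ is one-dimensional and generated by $\lambda$. This defines $c(\psi)$, which is real because the kernel is Lagrangian. For the filling $E(g)$, the displayed map remains an isomorphism whenever $g\neq c(\psi)$. Finally, the bordism class is the image of $[E,\partial E]$ in $H_3(B\Z_\ell,\mathrm{pt})$, and so is independent of the filling.
\end{proof}

The number $c(\psi)$ is a version of the slope of Degtyarev--Florens--Lecuona \cite{DFL22}. If we reverse the orientation of $E$ and keep $\mu$, then both $\lambda$ and $c(\psi)$ change sign.

\subsection{Characters on cyclic covers}
In this subsection, $K$ is a knot whose Alexander polynomial $\Delta$ is irreducible and not cyclotomic. Fix a root $\alpha$ of $\Delta$ and a Galois number field $\Bbbk$ containing it. All roots of $\Delta$ have the same logarithmic Weil height $h(\alpha)$, which is positive by Kronecker's theorem. Let $\wt E$ be the infinite cyclic cover of the exterior of $K$, with deck transformation $t_K$.

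\begin{defn}
Let $\fl$ be a prime of $\Bbbk$ with residue field $\F_\ell$, where $\ell$ is an odd prime dividing neither the leading coefficient nor the discriminant of $\Delta$. Let $m$ be the multiplicative order of $\alpha$ modulo $\fl$. We call $\fl$ \emph{good} if $\alpha^{\pm1}$ are the only roots of $\Delta$ whose $m$--th power is $1$ modulo $\fl$.
\end{defn}

For a good prime, let $E$ be the $m$--fold cyclic cover of the exterior of $K$. Let $\mu$ be the preimage of a meridian, and let $\lambda$ be a lift of the longitude. The $\alpha$--eigenspace of $t_K$ on $H^1(\wt E;\F_\ell)$ is a line. Its elements descend uniquely to classes $x\in H^1(E;\F_\ell)$ with $x(\mu)=0$. Put $\psi_x=\zeta^x$, where $\zeta=\exp(2\pi i/\ell)$.

\begin{lem}\label{lem:admissible}
For $x\neq0$, the character $\psi_x$ is admissible.
\end{lem}

\begin{proof}
Put $N=E(\infty)$. By the Wang sequence, $H^1(N;\F_\ell)$ has a basis $\theta,x,y$, where $\theta$ defines the infinite cyclic cover and $y$ comes from the $\alpha^{-1}$--eigenspace. Milnor's duality pairing \cite{Mil68} is nonsingular and $t_K$--invariant, so $\theta\cup x\cup y\neq0$. Thus $H^*(N;\F_\ell)$ is the exterior algebra on these three classes.

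We now use a standard modular estimate; compare \cite{PS10}. Let $\mathcal O$ be the localization of $\Z[\zeta]$ at $\varpi=\zeta-1$. Since $\ell$ is odd, we have $\mathcal O/\varpi^2=\F_\ell[\varpi]/\varpi^2$, and $\zeta^x=1+x\varpi$ in this ring. Hence the first differential of the Bockstein spectral sequence for the $\psi_x$--twisted cochain complex over $\mathcal O$ is the cup product with $\pm x$. This differential is exact on the exterior algebra. Therefore the cohomology over $\mathcal O$ is torsion, and $H_*(N;\psi_x)=0$.

The bordism class is detected by $\langle x\cup\mathrm{Bock}(x),[N]\rangle\in\F_\ell$. The deck transformation preserves $[N]$ and multiplies $x$ by $\alpha$. Since $\alpha^2\not\equiv1\pmod\fl$, this number is zero.
\end{proof}

\begin{defn}
The \emph{mean slope} of $K$ at a good prime $\fl$ is
\[
\bar c_K(\fl)=\frac1{\ell-1}\sum_{x\neq0}c(\psi_x).
\]
\end{defn}

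The exterior of $-K$ is that of $K$, with the opposite orientation and the same meridian. Hence $\bar c_{-K}(\fl)=-\bar c_K(\fl)$.

\begin{lem}\label{lem:primes}
Suppose that $\alpha$ is a positive power of $\beta\in\Bbbk$, and let $B$ be a positive integer. There are infinitely many good primes modulo which the order of $\beta$ is prime to $B$.
\end{lem}

\begin{proof}
We use the following consequence of Kummer theory and Chebotarev's theorem \cite{Per09}. Let $\gamma_1,\ldots,\gamma_r\in\Bbbk^\times$ be multiplicatively independent. Prescribe the valuations, at finitely many rational primes, of the orders of the $\gamma_j$ modulo $\fl$. Then the primes $\fl$ realizing these valuations have positive density. In particular, infinitely many of them have degree one.

Choose $\gamma_1=\beta,\gamma_2,\ldots,\gamma_r$ so that every root of $\Delta$ has a positive power of the form $\prod_j\gamma_j^{a_j}$. Let $\ell_0$ be a prime dividing none of the nonzero exponents which occur. Enlarge $B$ so that it is divisible by $\ell_0$ and by the number of roots of unity in $\Bbbk$. We require that the order of $\beta$ be prime to $B$, and that the order of $\gamma_j$ have $\ell_0$--adic valuation $j-1$. Then $m$ is prime to $B$.

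Let $\alpha'\neq\alpha^{\pm1}$ be a root of $\Delta$. If $\alpha'$ is multiplicatively independent of $\beta$, then its order is divisible by $\ell_0$. Otherwise, $h(\alpha')=h(\alpha)$ implies that $\alpha'$ is the product of $\alpha^{\pm1}$ with a nontrivial root of unity. In both cases $\alpha'^{\,m}\not\equiv1\pmod\fl$, once $\ell$ is large.
\end{proof}

\section{Construction of definite 4-manifolds}\label{sec:construction}

In this section, we fix a $4$--manifold $V$ with the rational homology of $S^1$, a generator $\theta$ of $H^1(V;\Z)$, and a character $\psi$ on $V$. We also fix a decomposition along tori
\[
\partial V=C\cup E_1\cup\cdots\cup E_s\qquad(s\geq2),
\]
where $C$ is connected and the $(E_i,\mu_i,\lambda_i)$ are disjoint manifolds as in Section~\ref{sec:slopes}. Put $\R^s_0=\{v\in\R^s\mid\sum_iv_i=0\}$. We make the following assumptions.
\begin{itemize}
\item[(A1)] We have $\theta(\mu_i)\neq0$ for all $i$. For some symmetric matrix $\Lambda$, the kernel $L_C$ of $H_1(\partial C;\R)\to H_1(C;\R)$ is spanned by
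\[
\sum_i\lambda_i\qquad\text{and}\qquad\sum_iv_i\Bigl(\mu_i+\sum_j\Lambda_{ij}\lambda_j\Bigr)\quad(v\in\R^s_0).
\]
\item[(A2)] The character $\psi$ is trivial on $C$, and admissible of order $\ell$ on each $E_i$.
\item[(A3)] We have $H_*(V;\psi\omega^\theta)=0$ for all but finitely many $\omega$.
\item[(A4)] If $S$ is a nonempty proper subset of $\{1,\ldots,s\}$, then no character on $V$ equals $\psi$ on $\bigcup_{i\in S}E_i$ and is trivial on the rest of $\partial V$.
\end{itemize}
Put $c_i=c(\psi|_{E_i})$.

\begin{defn}
Let $g=(g_1,\ldots,g_s)$ be an element of $\Q^s$ or the tuple $\infty=(\infty,\ldots,\infty)$. Let $A_g$ be the union of the solid tori used in the fillings $E_i(g_i)$. We define
\[
X_g=V\cup_{\partial V}\Theta\bigl(C,\ E_1\sqcup\cdots\sqcup E_s,\ A_g\bigr).
\]
Its boundary components are $Y_0=C\cup A_g$ and $Y_i=E_i(g_i)$.
\end{defn}

Equivalently, $X_g$ is obtained from $V$ by attaching $s$ round handles. Each consists of a $2$--handle along a filling curve and a $3$--handle. The character $\psi$ extends over $X_g$ and is trivial on $Y_0$.

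\begin{prop}\label{prop:signature}
For $g\in\Q^s$, let $G$ be the restriction of the form $\operatorname{diag}(g)-\Lambda$ to $\R^s_0$. There is a sign $\varepsilon$ such that
\[
\varepsilon\,\sigma(X_g)=\sign G,\qquad
\varepsilon\,\sigma(X_g;\psi)=\sign G-\sum_{i=1}^s\sign(g_i-c_i).
\]
\end{prop}

\begin{proof}
Let $L_g$, $L_c$ and $L_\infty$ be spanned by the classes $\mu_i+g_i\lambda_i$, $\mu_i+c_i\lambda_i$ and $\lambda_i$, respectively. Normalize the sign of the Maslov index so that
\[
\tau(L_c,L_\infty,L_g)=\sum_i\sign(g_i-c_i).
\]
Symplectic reduction along $\sum_i\lambda_i\in L_C\cap L_\infty$ then gives $\tau(L_C,L_\infty,L_g)=\sign G$. The Lagrangian determined by the $E_i$ is $L_\infty$ for untwisted coefficients and $L_c$ for $\psi$. Thus, by Wall's theorem,
\begin{equation}\label{eq:wall}
\varepsilon\,\sigma(X_g)=\tau(L_C,L_\infty,L_g),\qquad
\varepsilon\,\sigma(X_g;\psi)=\varepsilon\,\sigma(V;\psi)+\tau(L_C,L_c,L_g).
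\end{equation}
These formulas also hold for $g=\infty$. In particular, $\sigma(X_\infty)=0$.

We claim that $\sigma(X_\infty;\psi)=0$. The class $\theta$ extends over $X_\infty$. Let $\omega\neq1$ be close to $1$. Then $\psi\omega^\theta$ is nontrivial on each torus $\partial E_i$, so there is no Maslov correction, and (A3) gives $\sigma(X_\infty;\psi\omega^\theta)=0$. Hence
\[
\rho(Y_0,\omega^\theta)+\sum_i\rho(E_i(\infty),\psi\omega^\theta)=0.
\]
Here $b_1(Y_0)=b_1(\partial V)=1$, so the first term vanishes by (R2). Letting $\omega\to1$ and using (R1) proves the claim.

Now subtract the case $g=\infty$ of \eqref{eq:wall} from the general case. The cocycle identity gives
\[
\varepsilon\,\sigma(X_g;\psi)=\tau(L_C,L_c,L_g)-\tau(L_C,L_c,L_\infty)
=\tau(L_C,L_\infty,L_g)-\tau(L_c,L_\infty,L_g).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:violation}
Suppose that $c_1+c_2\neq\Lambda_{11}+\Lambda_{22}-2\Lambda_{12}$. Then, for some $g\in\Q^s$ and some orientation, $(X_g,\psi)$ satisfies the hypotheses of Theorem~\ref{thm:ineq}, and
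\[
\chi(X_g)=0,\qquad\sigma(X_g;\psi)=-3.
\]
\end{prop}

\begin{proof}
We treat the case $c_1+c_2>\Lambda_{11}+\Lambda_{22}-2\Lambda_{12}$. For the other case, reverse all inequalities and signs.

Choose rational numbers $g_1<c_1$ and $g_2<c_2$ with $g_1+g_2>\Lambda_{11}+\Lambda_{22}-2\Lambda_{12}$. Then $G$ is positive on $(1,-1,0,\ldots,0)$. Hence $G$ is positive definite when $g_3,\ldots,g_s$ are sufficiently large, and we may also assume that $g_i>c_i$ for $i\geq3$. Proposition~\ref{prop:signature} gives
\[
\varepsilon\,\sigma(X_g)=s-1,\qquad\varepsilon\,\sigma(X_g;\psi)=(s-1)-(s-4)=3.
\]

The handle description shows that $\chi(X_g)=0$ and $b_1(X_g)=0$. Since there are $s+1$ boundary components, we have $b_3(X_g)=s$ and $b_2(X_g)=s-1$. Thus $X_g$ is definite. Its intersection form is in particular nondegenerate, so all boundary components are rational homology spheres. Orient $X_g$ to be negative definite. Then $\sigma(X_g;\psi)=-3$.

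Conditions (i) and (ii) follow from (A2) and Lemma~\ref{lem:slope}. If a character $\psi'$ violated (iii), then $(\psi\psi')^{(\ell+1)/2}$ would violate (A4).
\end{proof}

\section{Yang--Mills theory near flat connections}

In this section, we prove Theorem~\ref{thm:ineq}. For the standard analytic background, see \cite{DK90}. Put
\[
k=b_1(X;\psi)-b^+(X;\psi).
\]
The twisted homology of $\partial X$ vanishes in degrees $1$ and $2$, and is one-dimensional in degree $0$. Hence the twisted intersection form is nondegenerate, and $b_3(X;\psi)=b_1(X;\psi)+1$. It follows that
\[
\chi(X)+\sigma(X;\psi)+1=-2k.
\]
We must therefore show that $k\leq0$.

\subsection{A closed smooth 4-manifold}
For $i\geq1$, condition (ii) gives a connected manifold $N_i$ with $\partial N_i=-Y_i$ over which $\psi$ extends with order $\ell$. After surgery on circles, we may assume that $\pi_1(N_i)=\Z_\ell$. Let $N_0$ be a simply connected manifold with $\partial N_0=-Y_0$, and put
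\[
Z=X\cup N_0\cup\cdots\cup N_s.
\]

We modify $N_0$ by connected sums with closed simply connected manifolds. A sum with the $E_8$--manifold, if necessary, kills the Kirby--Siebenmann invariant of $Z$. Sums with $S^2\times S^2$ then make $Z$ smoothable \cite[8.6]{FQ90}. Finally, we arrange that $Z$ has a smooth summand $\C P^2\#\overline{\C P^2}$ and that $\chi(Z)+\sigma(Z)\equiv0\pmod4$. By Wu's criterion, $Z$ is then almost complex. Fix an almost Hermitian metric.

The manifold $X$ need not be a smooth submanifold of $Z$. However, the interior $U_i$ of $N_i$ is open in $Z$ and hence smooth. The Mayer--Vietoris sequence gives
\begin{equation}\label{eq:betti}
b_1(Z)=0,\qquad b^+(Z)=\sum_ib^+(N_i),\qquad
b_1(Z;\psi)-b^+(Z;\psi)+\sum_ib^+(N_i;\psi)=k.
\end{equation}

\subsection{The modified instanton equation}
Consider the $SO(3)$--bundle $\xi=\R\oplus\C_\psi$ on $Z$, which we identify with its adjoint bundle. It satisfies $p_1(\xi)=0$. Fix a point $z\in U_1$ and a loop $\gamma$ at $z$ generating $\pi_1(U_1)$. Let $T=SO(2)\subset SO(3)$.

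The $L^2_5$ connections on $\xi$, modulo gauge transformations which are trivial at $z$, form a Hilbert manifold with an $SO(3)$--action. Let $\mathcal B$ be the subset where the holonomy around $\gamma$ lies in a small open arc of $T$ containing $\psi(\gamma)$. By equivariance of the holonomy, $\mathcal B$ is a $T$--invariant submanifold with normal bundle $\mathfrak{so}(3)/\mathfrak t$.

Let $R\subset\mathcal B$ consist of the flat connections whose restriction to each $U_i$ is isomorphic to $\R\oplus\C_\psi$. It is homeomorphic to a closed subset of $\operatorname{Hom}(\pi_1(Z),SO(3))$, and so is compact. Since the groups $\pi_1(U_i)$ are finite, every flat connection in $\mathcal B$ sufficiently close to $R$ belongs to $R$.

For each $i$, choose a space $P_i'$ of compactly supported closed real $2$--forms on $U_i$ which maps isomorphically onto a maximal positive subspace of $H^2_c(U_i;\R)$. Choose a complex space $P_i''$ of $\C_\psi$--valued forms in the same way, with $P_0''=P_0'\otimes\C$. The automorphism group of the flat bundle $\R\oplus\C_\psi$ on $U_i$ is $SO(3)$ for $i=0$ and $T$ for $i\geq1$. It preserves $P_i'\oplus P_i''$.

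For $A\in R$, we transport these forms by isomorphisms of flat bundles over the $U_i$. This gives a well-defined space
\[
\mathcal P_A\cong\bigoplus_i(P_i'\oplus P_i'')
\]
of $d_A$--closed $\xi$--valued $2$--forms on $Z$. These spaces form a $T$--equivariant vector bundle $\mathcal P\to R$. The automorphism groups above are connected, so an orientation of the right-hand side orients $\mathcal P$.

Write $\eta\cdot\eta'=\int_Z\langle\eta\wedge\eta'\rangle$. We call a form $\eta$ \emph{null} for $A\in R$ if $\eta\cdot\eta=0$ and $\eta\cdot\varphi=0$ for all $\varphi\in\mathcal P_A$.

\begin{lem}\label{lem:null}
Suppose that $A_\nu\to A\in R$ in $L^2_5$, and that $F_{A_\nu}/\delta_\nu\to\eta$ in $C^1$ for some positive numbers $\delta_\nu\to0$. Then $\eta$ is null for $A$.
\end{lem}

\begin{proof}
The Bianchi identity gives $d_A\eta=0$, and the Chern--Weil formula gives $\eta\cdot\eta=0$.

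Next, pull $A_\nu$ back by a smooth map $S^2\to Z$. Let $h_\nu(\vartheta)$ be the holonomy of the loop which runs from the north pole to the south pole along the meridian $\vartheta\in[0,2\pi]$ and returns along the meridian $0$. Then $h_\nu(0)=h_\nu(2\pi)=1$. Up to sign, $h_\nu^{-1}dh_\nu$ is the integral of $F_{A_\nu}$ along the meridians, after parallel transport to the north pole. In particular, $dh_\nu=O(\delta_\nu)$ and $h_\nu=1+O(\delta_\nu)$. Therefore
\[
\int_0^{2\pi}h_\nu^{-1}dh_\nu=\int_0^{2\pi}dh_\nu+O(\delta_\nu^2)=O(\delta_\nu^2).
\]
Divide by $\delta_\nu$ and pass to the limit. We find that $\int_{S^2}\eta=0$ in an $A$--parallel trivialization.

Since $\pi_1(U_i)$ is finite, the transfer and the Hurewicz theorem show that $H_2(U_i;\xi)$ is spanned by spheres with parallel coefficients. Hence the class of $\eta$ vanishes on $U_i$. It therefore pairs trivially with every compactly supported closed form there.
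\end{proof}

Let $\|\cdot\|$ be the $L^2$ norm. The pairing is positive definite on $\mathcal P_A$, so $\varphi\mapsto\varphi^+$ embeds $\mathcal P$ as a bundle $\mathcal P^+$ of self-dual forms. By compactness of $R$, there is $\kappa>0$ such that every null form $\eta$ and every $\varphi\in\mathcal P_A$ satisfy
\begin{equation}\label{eq:gap}
\|\eta^+-\varphi^+\|^2\ \geq\ (\eta-\varphi)\cdot(\eta-\varphi)\ =\ \varphi\cdot\varphi\ \geq\ \kappa^2\|\varphi^+\|^2 .
\end{equation}

Let $\Omega^+\to\mathcal B$ be the Hilbert bundle of self-dual $\xi$--valued forms of class $L^2_4$. By equivariant extension and approximation, there is a smooth invariant subbundle $\mathcal Q\subset\Omega^+$ over a neighborhood of $R$ whose restriction to $R$ is arbitrarily close to $\mathcal P^+$. By \eqref{eq:gap}, we may assume that no nonzero element of $\mathcal Q_A$, for $A\in R$, is the self-dual part of a null form. We consider the equation
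\begin{equation}\label{eq:modified}
F_A^+\in\mathcal Q_A .
\end{equation}

\begin{prop}\label{prop:compact}
In a sufficiently small neighborhood of $R$, the set of solutions of \eqref{eq:modified} is $R$.
\end{prop}

\begin{proof}
Otherwise, there are solutions $A_\nu\notin R$ converging to some $A\in R$. For large $\nu$ they are not flat. Since $p_1(\xi)=0$, we have
\[
\delta_\nu:=\|F^+_{A_\nu}\|=\|F^-_{A_\nu}\|>0.
\]
As $\mathcal Q$ has finite rank, the forms $F^+_{A_\nu}/\delta_\nu$ are bounded in $L^2_4$. The Bianchi identity reads $d_{A_\nu}F^-_{A_\nu}=-d_{A_\nu}F^+_{A_\nu}$, and $d$ has injective symbol on anti-self-dual forms. Elliptic estimates therefore bound $F_{A_\nu}/\delta_\nu$ in $L^2_4$.

A subsequence converges in $C^1$ to a form $\eta$ with $\eta^+\in\mathcal Q_A$ and $\|\eta^+\|=1$. By Lemma~\ref{lem:null}, $\eta$ is null. This contradicts the choice of $\mathcal Q$.
\end{proof}

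\subsection{Counting reducible solutions}
Equation \eqref{eq:modified} defines a $T$--equivariant Fredholm section of $\Omega^+/\mathcal Q$. Along $R$, its index bundle is
\[
\mathcal I=\operatorname{Ind}(d_A^*\oplus d_A^+)+\mathfrak t+\mathcal P .
\]
We orient $\mathcal I$ by Donaldson's method \cite{Don87}. Under the usual identifications, $d_A^*\oplus d_A^+$ has the same symbol as the complex linear operator $\bar\partial_A^*\oplus\bar\partial_A$ on $\Omega^{0,1}(\xi\otimes\C)$. The linear homotopy between them is gauge equivariant, and it orients the first summand. Fix an orientation of $\mathfrak t$. The bundle $\mathcal P$ was oriented above.

\begin{lem}\label{lem:fixed}
The fixed set $R^T$ is finite and nonempty. At each of its points, the $T$--invariant part of the linearized equation is invertible, and the remaining part has weight one and complex index $k$. The orientation of $\mathcal I$ determined by this decomposition differs from the chosen orientation by a sign which is the same at all points of $R^T$.
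\end{lem}

\begin{proof}
A point of $R^T$ is a flat bundle $\R\oplus\C_{\psi'}$, where $\psi'$ equals $\psi$ on $U_0\cup U_1$ and equals $\psi^{\pm1}$ on each other $U_i$. There are finitely many of these because $b_1(Z)=0$, and $\psi$ gives one of them. By (iii), we have $\psi'=\psi$ on every $U_i$. Hence the isomorphisms defining $\mathcal P_A$ can be chosen to preserve the trivial summand and the complex structure of the other summand. It follows that $\mathcal P_A=\bigoplus_iP_i'\oplus\bigoplus_iP_i''$ as an oriented representation of $T$.

Up to the small perturbation from $\mathcal P^+$ to $\mathcal Q$, the invariant part of the linearization is
\[
d^+\colon\Omega^1(Z)/d\Omega^0(Z)\longrightarrow\Omega^+(Z)\Big/\bigoplus_i(P_i')^+ .
\]
By \eqref{eq:betti}, we have $b_1(Z)=0$, and $\bigoplus_iP_i'$ represents a maximal positive subspace of $H^2(Z;\R)$. So this operator is invertible. Neither it nor the homotopy used to orient it depends on $\psi'$.

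The remaining part has complex index $b_1(Z;\psi')-b^+(Z;\psi')+\sum_i\dim_\C P_i''$. By the index theorem this is independent of $\psi'$, and by \eqref{eq:betti} it equals $k$. On this part of $\operatorname{Ind}(d_A^*\oplus d_A^+)$ there are two complex structures, one from $T$ and one from the almost complex structure of $Z$. They agree on one summand of $\C_{\psi'}\otimes_\R\C$ and are opposite on the other. Thus the two orientations differ by $(-1)^j$, where $j$ is the index of $\bar\partial^*\oplus\bar\partial$ coupled to a flat line bundle. This too is independent of $\psi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Since $R$ is compact, there is a smooth invariant subbundle $\mathcal E\supset\mathcal Q$ of finite rank such that the linearization of $F^+$ is surjective modulo $\mathcal E$ along $R$. Near $R$, the set
\[
\mathcal U=\{A\in\mathcal B\mid F_A^+\in\mathcal E_A\}
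\]
is a finite-dimensional $T$--manifold. The curvature defines an equivariant section of $\mathcal E/\mathcal Q\to\mathcal U$. By Proposition~\ref{prop:compact}, its zero set is the compact set $R$.

After shrinking $\mathcal U$, the orientation of $\mathcal I$ gives a relative orientation of this bundle. Pull back the equivariant Thom class by the section and integrate over $\mathcal U$. The result lies in $H^*(BT;\Q)=\Q[x]$. By the localization formula \cite{AB84} and Lemma~\ref{lem:fixed}, it equals
\[
\pm|R^T|\,x^{-k}.
\]
Since $R^T$ is nonempty, we conclude that $k\leq0$.
\end{proof}

Combining Theorem~\ref{thm:ineq} with Proposition~\ref{prop:violation}, we obtain:

\begin{cor}\label{cor:slope}
Under the assumptions (A1)--(A4), we have
\[
c_1+c_2=\Lambda_{11}+\Lambda_{22}-2\Lambda_{12}.
\]
\end{cor}

\section{Application to cables}

\subsection{Calculation of the mean slope}
Let $K$ be a knot whose Alexander polynomial $\Delta$ is irreducible and not cyclotomic, and write $K_{1,1}=K$. By a \emph{relation} for $K$ we mean a nonempty connected sum
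\[
J=\mathop{\#}_a\ \epsilon_aK_{p_a,q_a}\qquad(\epsilon_a=\pm1,\ p_a\geq1,\ q_a\geq1)
\]
which is topologically slice. We require that $q_a=1$ when $p_a=1$, and that no pair $(p_a,q_a)$ occur with both signs.

Fix a winding number $p$ which occurs in $J$. Write $p=de$, where $e$ is odd and $d$ is a power of a prime, with $d>1$ if $p>1$.

\begin{prop}\label{prop:mean}
Let $\beta\in\Bbbk$ satisfy $\beta^e=\alpha$, and suppose that $\beta$ is Galois conjugate to $\beta^{-1}$. Then there is a positive integer $B$ with the following property. For all but finitely many good primes $\fl$ modulo which the order of $\beta$ is prime to $B$, we have
\[
\bar c_K(\fl)=0\quad\text{if }p=1,\qquad\bar c_K(\fl)>0\quad\text{if }p>1.
\]
\end{prop}

\begin{proof}
Let $W$ be the exterior of a locally flat slice disk for $J$ \cite[9.3]{FQ90}, and put $M=\partial W$. Let $\wt W$ and $\wt M$ be the infinite cyclic covers, with deck transformation $t$. Since $W$ is a homology circle, $t-1$ is invertible on the finitely generated $\Z[t^{\pm1}]$--module $H=H_1(\wt W;\Z)$. Moreover, $\wt W$ has finite-dimensional homology over every field. By Milnor duality \cite{Mil68}, the image
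\[
\mathcal V\subset H^1(\wt M;\Bbbk)
\]
of $H^1(\wt W;\Bbbk)$ is a $t$--invariant Lagrangian for the cup product.

\smallskip
\noindent\emph{Step 1: an eigenvector of minimal support.}
The companion exterior in the $a$--th summand lifts to $p_a$ copies of $\wt E$ in $\wt M$. They are permuted cyclically by $t$, and $t^{p_a}$ acts on each as $t_K$. Extension by zero embeds their cohomology groups $H^1(\wt E,\partial\wt E)=H^1(\wt E)$ as orthogonal summands of $H^1(\wt M;\Bbbk)$. The remaining summand comes from the torus knots $T_{p_a,q_a}$, so the eigenvalues of $t$ on it are roots of unity.

Put $u=t^d$. The eigenvalues of $u$ on the copies in the $a$--th summand have height $d\,h(\alpha)/p_a$, while $h(\beta)=d\,h(\alpha)/p$. So $\beta^{\pm1}$ occur as eigenvalues only where $p_a=p$.

Let $I$ be the set of $u$--orbits of the copies with $p_a=p$. Each such summand of $J$ contributes $d$ orbits. On the subspace belonging to an orbit, $u$ has characteristic polynomial $\Delta(u^e)$, whose roots are simple. Hence the generalized eigenspaces for $\beta$ and $\beta^{-1}$ are sums of lines indexed by $I$, and the two lines with the same index are dual to each other.

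The eigenspaces $\mathcal V_\beta$ and $\mathcal V_{\beta^{-1}}$ are annihilators of one another. A Galois automorphism sending $\beta$ to $\beta^{-1}$ interchanges them and preserves the index of each line. Therefore $\dim\mathcal V_\beta=|I|/2>0$, and $\mathcal V_\beta$ contains none of the lines.

Choose a nonzero $v\in\mathcal V_\beta$ of minimal support, and label its support $\{1,\ldots,s\}\subset I$. Then $s\geq2$. For a nonempty proper subset $S$ of the support, the truncation $v_S$ does not lie in $\mathcal V$. So there is a class
\[
z_S\in\ker\bigl(H_1(\wt M;\Z)\to H\bigr)\qquad\text{with}\qquad v_S(z_S)\neq0 .
\]

\smallskip
\noindent\emph{Step 2: a finite cover.}
Let $B$ be a common multiple of $p$ and of the orders of the roots of unity which are eigenvalues of $t$ on $H\otimes\C$. Let $\fl$ be as in the statement. Then $\beta$ and $\alpha$ have the same order $m$ modulo $\fl$. Put $n=dm$, and let $V$ be the $n$--fold cyclic cover of $W$.

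If an $n$--th root of unity were an eigenvalue of $t$ on $H\otimes\C$, then its order would divide $d$. This is impossible, because $d$ is a prime power and $t-1$ is invertible on $H$. Hence $b_1(V)=1$. Since $\chi(V)=0$ and $b_3(V)=0$, the manifold $V$ has the rational homology of $S^1$.

As $\gcd(n,p)=d$, each orbit $i\in I$ projects to a submanifold $E_i\subset\partial V$. It is a copy of the $m$--fold cover $E$, up to orientation. Let $C$ be the closure of the complement of $E_1\cup\cdots\cup E_s$ in $\partial V$.

\smallskip
\noindent\emph{Step 3: the character.}
Let $H'\subset H$ be the image of $H_1(\wt M;\Z)$. The class $v$ factors through $H'$, and its values form a finitely generated $\Z[\beta^{\pm1}]$--module. Also, the $\Z$--torsion of $H/H'$ has finite exponent, since $\Z[t^{\pm1}]$ is Noetherian. After excluding finitely many $\fl$, we may therefore assume the following:
\begin{itemize}
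\item the class $v$ is $\fl$--integral;
\item each of its $s$ components, and each number $v_S(z_S)$, is nonzero modulo $\fl$;
\item the group $H/H'$ has no $\ell$--torsion.
\end{itemize}

The reduction $\bar v\colon H'\to\F_\ell$ is $t^n$--invariant. Consider the exact sequence
\[
\ker\bigl(t^n-1\colon H/H'\to H/H'\bigr)\longrightarrow H'/(t^n-1)\longrightarrow H/(t^n-1).
\]
The first group is a torsion group without $\ell$--torsion, and the last group is finite. So $\zeta^{\bar v}$ extends to a character of $H/(t^n-1)$ whose order is a power of $\ell$. We have $H_1(V;\Z)=H/(t^n-1)\oplus\Z\mu_0$, where $\mu_0$ is the preimage of a meridian of $J$. Setting $\psi(\mu_0)=1$ defines a character $\psi$ on $V$.

By construction, $\psi$ is trivial on $C$. On $E_i$, for $1\leq i\leq s$, it equals $\psi_{x_i}$ for some $x_i\neq0$ in the $\alpha$--eigenspace. Thus (A2) follows from Lemma~\ref{lem:admissible}. Evaluating on the images of the classes $z_S$ proves (A4).

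Condition (A3) follows from the argument of Casson and Gordon \cite{CG86}. The chain complex of $V$ twisted by $\psi\omega^\theta$ is defined over a ring of Laurent polynomials in $\omega$ with cyclotomic integer coefficients. Modulo the prime above $\ell$, it becomes the chain complex of $\wt W$ over $\F_\ell$, which is acyclic over $\F_\ell(\omega)$. Hence the original complex is acyclic over $\C(\omega)$.

The same arguments apply to $\psi^j$ for $1\leq j\leq\ell-1$.

\smallskip
\noindent\emph{Step 4: the matrix $\Lambda$.}
For $i\in I$, let $\epsilon_iK_{p,q_i}$ be the corresponding summand of $J$. Write $i\sim j$ if $i$ and $j$ belong to the same summand.

Suppose first that $\epsilon_i=1$. The regular fiber of the cable space is
\[
q_i\mu_K+p\lambda_K=pq_i\mu'+\lambda',
\]
where $(\mu_K,\lambda_K)$ and $(\mu',\lambda')$ are the meridian--longitude pairs of $K$ and $K_{p,q_i}$. In the $n$--fold cover of the cable space, all lifts of $m$ times the fiber are homologous. Moreover, $\lambda'$ cobounds a part of a Seifert surface with $p$ copies of $\lambda_K$, and this surface lifts. Writing $\lambda'$ also for its lift, we obtain
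\[
q_i\mu_i+pm\lambda_i=eq_i\mu_0+m\lambda',\qquad\lambda'=e\sum_{j\sim i}\lambda_j .
\]
If $\epsilon_i=-1$, then the signs of all the longitudes are reversed.

In $H_1(C;\R)$, we have $\lambda_j=0$ for $j$ outside the support of $v$. A lift of the capped-off Seifert surface of $J$ gives $\sum_{i=1}^s\lambda_i=0$. The relations above become $\mu_i+\sum_j\Lambda_{ij}\lambda_j=e\mu_0$, where
\[
\Lambda_{ij}=
\begin{cases}
\dfrac{\epsilon_im}{q_i}\,(p\,\delta_{ij}-e)&\text{if }i\sim j,\\[2mm]
0&\text{otherwise}.
\end{cases}
\]
Since $L_C$ has dimension $s$, this proves (A1).

\smallskip
\noindent\emph{Step 5: averaging.}
Apply Corollary~\ref{cor:slope} to $\psi^j$. Its slope on $E_i$ is $\epsilon_i\,c(\psi_{jx_i})$. Averaging over $1\leq j\leq\ell-1$ gives
\[
(\epsilon_1+\epsilon_2)\,\bar c_K(\fl)=
\begin{cases}
2mp\,\epsilon_1/q_1&\text{if }1\sim2,\\
m(p-e)\,(\epsilon_1/q_1+\epsilon_2/q_2)&\text{otherwise}.
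\end{cases}
\]

If $p=1$, then $\epsilon_1=\epsilon_2$ and the second case applies with $p=e$. Hence $\bar c_K(\fl)=0$.

If $p>1$, then $p>e$. In this case $\epsilon_1=-\epsilon_2$ would force $q_1=q_2$, which the definition of a relation excludes. So $\epsilon_1=\epsilon_2$, and $\bar c_K(\fl)>0$ in both cases.
\end{proof}

\subsection{Linear independence}

\begin{lem}\label{lem:root}
For every odd $e\geq1$, some $e$--th root of $\alpha$ is Galois conjugate to its inverse.
\end{lem}

\begin{proof}
Take a Galois number field containing all $e$--th roots of $\alpha$. Since $\Delta$ is irreducible and symmetric, some automorphism $\phi$ sends $\alpha$ to $\alpha^{-1}$. Replacing $\phi$ by an odd power, we may assume that its order is a power of two. Then $\beta\mapsto\phi(\beta)^{-1}$ is a permutation of the $e$ roots whose order is a power of two. As $e$ is odd, it has a fixed point.
\end{proof}

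\begin{proof}[Proof of Theorem~\ref{thm:main}]
The signature function of a knot jumps at every simple root of its Alexander polynomial on the unit circle. Since $K$ has finite order, $\Delta$ is therefore not cyclotomic. Some positive multiple of $K$ is a relation with winding number $1$.

Suppose that the cables are linearly dependent. This gives a second relation, containing a winding number $p=de>1$. Choose $\beta$ by Lemma~\ref{lem:root}, and choose $\Bbbk$ to contain it. Apply Proposition~\ref{prop:mean} to the first relation with the root $\alpha$, and to the second with the root $\beta$. By Lemma~\ref{lem:primes}, there is a good prime $\fl$ to which both conclusions apply. Then $\bar c_K(\fl)=0$ and $\bar c_K(\fl)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Suppose that both families are linearly dependent. Since $K_{p,-q}=-(-K)_{p,q}$, there are relations for $K$ and for $-K$, containing winding numbers $de>1$ and $d'e'>1$ respectively.

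Let $\beta$ be an $ee'$--th root of $\alpha$ given by Lemma~\ref{lem:root}. Apply Proposition~\ref{prop:mean} to the two relations with the roots $\beta^{e'}$ and $\beta^e$. By Lemma~\ref{lem:primes}, there is a good prime $\fl$ with $\bar c_K(\fl)>0$ and $\bar c_{-K}(\fl)>0$. This contradicts $\bar c_{-K}(\fl)=-\bar c_K(\fl)$.
\end{proof}

\end{document}
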